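\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[top=1.25in,bottom=1.25in,left=1in,right=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}

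\begin{document}

\title{Algebraically Independent Real and Complex Continued Fractions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Martine Queff\'elec proved in 1998 that each Thue--Morse continued fraction $[0;a,b,b,a,\ldots]$ is transcendental. We show that these numbers, for all integers $1\le a<b$, are algebraically independent. More generally, we find all the algebraic relations among regular and Hurwitz continued fractions built by repeated doubling, a class that contains the Thue--Morse word, the period-doubling word and uncountably many others. Every relation comes from M\"obius transformations between pairs of numbers. As a consequence, the real and imaginary parts of such a Hurwitz continued fraction are algebraically independent unless it lies on a rational line or circle. The proof rests on a classification of invariant subvarieties for products of certain quadratic maps of the plane.
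\end{abstract}

\section{Introduction}

Algebraic numbers of degree at least three are expected to have complicated continued fractions. Most of the evidence consists of theorems saying that a simple expansion represents a quadratic or a transcendental number. The model case is the Thue--Morse continued fraction on two different letters,
\[
\tau_{a,b}:=[0;a,b,b,a,b,a,a,b,\ldots],
\]
whose transcendence for $a,b\in\N$ is due to Martine Queff\'elec \cite{que}. Larger classes of words were treated in \cite{adqz} and \cite{ab}, and Yann Bugeaud finally reached all automatic words. Gerardo Gonz\'alez Robert carried that result over to the complex continued fractions of Adolf Hurwitz (HCF); see also \cite{ggh}.

\begin{theorem}[Y. Bugeaud, \cite{bug}; G. Gonz\'alez Robert, \cite{gr}]\label{ThKnown}
Let $(a_n)_{n\ge1}$ be automatic and not ultimately periodic. If every $a_n$ is a positive integer, or if every $a_n$ is a Gaussian integer with $|a_n|\ge\sqrt8$, then $[0;a_1,a_2,\ldots]$ is transcendental.
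\end{theorem}

Theorem \ref{ThKnown} is proved with Schmidt's Subspace Theorem, and it concerns one number at a time. It does not decide whether $\tau_{1,2}+\tau_{1,3}$ is transcendental, nor whether the real part of an automatic HCF is. Algebraic independence is known for continued fractions which are values of linear Mahler functions. Some of them have rapidly growing partial quotients \cite{ntt}, and others are folded continued fractions such as $\sum 2^{-2^n}$ (see \cite{nis}, \cite{vdps}). We are not aware of an earlier result of this kind for two of the numbers $\tau_{a,b}$.

In the complex plane the question already arises for a single number: on which real algebraic curves can it lie? Circles are known to be special. Wieb Bosma and David Gruenewald \cite{bg} found algebraic numbers of every even degree over $\Q(i)$ with bounded HCF, and Robert Hines \cite{hines} accounted for such examples by rational circles all of whose points are badly approximable.

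We answer both questions for the following words. A set of non-negative integers is \emph{syndetic} if it is infinite and has bounded gaps.

\begin{definition}\label{DefWord}
An infinite word is a \textbf{doubling word} if it is not ultimately periodic and, after deleting a finite prefix, it is the limit of non-empty finite words $U_n$ obeying one of two rules.
\begin{enumerate}
\item[(T)] $U_{n+1}=U_nX_nU_n$. The $X_n$ are either letters from a finite alphabet or words from a set with two elements, and $\{n:X_n\ne X_{n+1}\}$ is syndetic.
\item[(M)] There are non-empty words $V_n$ such that each $(U_{n+1},V_{n+1})$ is $(U_nV_n,V_nU_n)$ or $(U_nU_n,V_nV_n)$. The first option is taken for a syndetic set of $n$.
\end{enumerate}
\end{definition}

Rule (M) gives the Thue--Morse word and its generalizations of Kakutani type. Rule (T) gives the period-doubling word and Toeplitz words such as $c_0c_1c_0c_2c_0c_1c_0c_3\ldots$. Non-periodic morphic images of the Thue--Morse and period-doubling words are included.

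\begin{theorem}\label{ThMain}
Let $\xi_1,\ldots,\xi_m\in\C$. Suppose that, for each $j$, the regular or the Hurwitz continued fraction of $\xi_j$ or of $\overline{\xi_j}$ is a doubling word. Then $\xi_1,\ldots,\xi_m$ are algebraically independent if and only if no two of them lie in the same orbit of $\PGL_2(\Q(i))$.
\end{theorem}

For regular continued fractions, $\Q(i)$ may be replaced by $\Q$. M\"obius relations do occur between numbers with different tails; for instance,
\begin{equation}\label{EqSwap}
(a+b)(1-\tau_{a,b}\tau_{b,a})=ab\,(\tau_{a,b}+\tau_{b,a}).
\end{equation}
Our main result, Theorem \ref{ThSeq}, is precise enough to detect them. It gives the next three statements.

\begin{corollary}\label{CorTM}
The numbers $\tau_{a,b}$, for all integers $1\le a<b$, are algebraically independent.
\end{corollary}

\begin{corollary}\label{CorToeplitz}
Fix two different $a,b\in\N$, and let $v(n)$ be the exponent of $2$ in $n$. The numbers $[0;c_{v(1)},c_{v(2)},c_{v(3)},\ldots]$, where $(c_n)_{n\ge0}$ runs over all sequences in $\{a,b\}$ whose constant runs have bounded length, are algebraically independent.
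\end{corollary}

\begin{corollary}\label{CorHCF}
Let $\zeta$ be a number whose HCF is a doubling word. Then $\Re(\zeta)$ and $\Im(\zeta)$ are algebraically independent unless $\zeta$ lies on a line or a circle with rational coefficients. For a Thue--Morse HCF $\zeta=\tau_{a,b}$, the exception occurs exactly when $(ab+2)^2$ and $(a-b)^2$ are both real.
\end{corollary}

We do not use the Subspace Theorem. The matrices of the words $U_n$ form an orbit under quadratic maps of a projective plane, closely related to the trace maps of spectral theory \cite{ap}. An auxiliary function in the style of Mahler (cf. \cite{nis}, \cite{af}) shows that an algebraic relation among the limits confines the joint orbit to a proper subvariety. Most of the work lies in classifying such subvarieties. For polynomials in one variable, the corresponding classification is due to Alice Medvedev and Thomas Scanlon \cite{ms}, and links between B\"ottcher coordinates, invariant varieties and transcendence appear in \cite{bb}, \cite{ngu}, \cite{xie}. Our maps have two variables. We control them through an invariant area form and through a line along which they linearize to classical Mahler functions.

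Section 2 translates doubling words into orbits. Section 3 studies the periodic compositions of our maps, and Section 4 classifies their invariant varieties (Theorem \ref{ThInv}). Section 5 proves Theorem \ref{ThSeq} and the statements above. Section 6 records further consequences, and Section 7 discusses the limits of the method.

\begin{notation}
We write $\N=\{1,2,\ldots\}$ and $\N_0=\N\cup\{0\}$. The transpose, the adjugate and the norm of a $2\times2$ matrix $A$ are $A^{\tp}$, $\adj A$ and $\|A\|$. Number fields are subfields of $\C$. The constants implied by $\ll$ and $\asymp$ never depend on $n$. We put
\[
M(a):=\begin{pmatrix}a&1\\1&0\end{pmatrix},\qquad M(a_1\ldots a_n):=M(a_1)\cdots M(a_n).
\]
\end{notation}

\section{Doubling Continued Fractions}

Let $\cP$ be the projective plane of non-zero symmetric $2\times2$ matrices up to scalars, and let $Z\subset\cP$ be the conic $\det=0$. We use the affine coordinates
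\[
W(s,t):=\begin{pmatrix}1&t\\t&t^2+s\end{pmatrix},
\]
and we identify the point $W(0,t)$ of $Z$ with $t$. For $C\in\cP\setminus Z$ define
\begin{equation}\label{EqSigma}
\sigma_C(W):=WCW=\tr(WC)\,W-\det(W)\adj C.
\end{equation}
This quadratic map is regular on $\cP\setminus Z$ and sends that set into itself. With $P(t):=(1,t)\,C\,(1,t)^{\tp}$, it reads
\begin{equation}\label{EqCoord}
\sigma_C(s,t)=\left(\frac{s^2\det C}{P(t)^2},\; t+\frac{sP'(t)}{2P(t)}\right).
\end{equation}
A \emph{change of basis} replaces $W$ by $AWA^{\tp}$ and $C$ by $(A^{\tp})^{-1}CA^{-1}$, where $A\in\GL_2(\C)$. It respects \eqref{EqSigma} and acts on $Z$ as a M\"obius transformation.

Given a sequence $(C_n)_{n\ge0}$ in $\cP\setminus Z$ with finitely many values, we call $\omega\in Z$ \textbf{good} if $\tr(\omega C_n)\neq0$ for all $n$. All but finitely many points of $Z$ are good. Each $\sigma_{C_n}$ is holomorphic near a good point, fixes it, and has finite fibres there.

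\begin{definition}\label{DefSeq}
A \textbf{doubling sequence} over a number field $K$ is a sequence of pairs $(W_n,C_n)$ of $K$-points of $\cP\setminus Z$ such that
\begin{enumerate}[i.]
\item $W_{n+1}=\sigma_{C_n}(W_n)$ for all $n$,
\item the $C_n$ take finitely many values, $\{n:C_n\ne C_{n+1}\}$ is syndetic, and the points $\adj C_n$ lie on a line $L$,
\item $W_n$ converges to a good point $\xi\in Z\setminus L$, called the \textbf{limit}.
\end{enumerate}
\end{definition}

If $\xi\ne\infty$ and $W_n=W(s_n,t_n)$, then \eqref{EqCoord} gives, for large $n$,
\begin{equation}\label{EqSpeed}
|s_{n+1}|\asymp|s_n|^2,\qquad -\log|s_n|\asymp2^n,\qquad |t_n-\xi|\ll|s_n|.
\end{equation}

\begin{proposition}\label{PropCF}
Let $\xi=[0;a_1,a_2,\ldots]$ be a regular or a Hurwitz continued fraction, and let $K$ be $\Q$ or $\Q(i)$ accordingly. If $a_1a_2\ldots=\lim U_n$ is a doubling word, then $\xi$ is the limit of a doubling sequence over $K$.
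\end{proposition}

\begin{proof}
Let $p_n/q_n$ be the convergents of $\xi$ and $z_n=[a_n;a_{n+1},\ldots]$. For an HCF we have $|z_n|\ge\sqrt2$, the sequence $(|q_n|)$ is strictly increasing, and numbers quadratic over $\Q(i)$ have ultimately periodic expansions (\cite{hur}; see \cite{gr}, Sections 2 and 3). For both algorithms, the identity $q_nz_{n+1}+q_{n-1}=z_1\cdots z_{n+1}$ therefore gives $|q_n|\asymp|z_1\cdots z_n|$ with absolute constants. The same holds for every tail of the expansion. As the columns of $M(a_1\ldots a_n)$ are $(q_n,p_n)^{\tp}$ and $(q_{n-1},p_{n-1})^{\tp}$, we get
\begin{equation}\label{EqQuasi}
\|M(XY)\|\asymp\|M(X)\|\,\|M(Y)\|\quad\text{for every factor }XY\text{ of }a_1a_2\ldots.
\end{equation}

\textsc{i.} We first build matrices $W_n,C_n$, not yet symmetric, with $W_{n+1}$ proportional to $W_nC_nW_n$. Under rule (T), take $W_n=M(U_n)$ and $C_n=M(X_n)$.

Under rule (M), let $A_n=M(U_n)$ and $B_n=M(V_n)$. For large $n$ they have determinant $1$ and a common trace $T_n$. Put $S_n=A_n+B_n-T_nI$. With either option, the Cayley--Hamilton theorem and its polarized form give
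\begin{equation}\label{EqS}
S_nA_n=B_nS_n,\qquad S_n^2=(\tr(A_nB_n)-2)I,\qquad S_{n+1}=T_nS_n.
\end{equation}
The word $U_nU_n$ is a factor of $a_1a_2\ldots$, because it equals $U_{n+1}$ or occurs in $V_{n+1}U_{n+1}$. So $A_n^2=T_nA_n-I$ and \eqref{EqQuasi} yield $|T_n|\gg\|A_n\|\to\infty$. By \eqref{EqS}, the $S_n$ with large $n$ are then multiples of one invertible matrix $S$, with $S^2$ scalar and $B_n=SA_nS^{-1}$. Let $e_n\in\{0,1\}$ be the parity of the number of times the first option is used before step $n$, and take $W_n=A_nS^{e_n}$ and $C_n=S^{e_{n+1}}$.

In both cases the $C_n$ span a vector space of dimension at most $2$. Rescale all the matrices to have determinant $1$, with signs such that
\begin{equation}\label{EqLin}
W_{n+1}=u_nW_n-C_n^{-1},\qquad u_n=\tr(W_nC_n).
\end{equation}
By \eqref{EqQuasi}, $\|W_{n+1}\|\asymp\|W_n\|^2$, so $|u_n|\gg\|W_n\|\to\infty$. After dropping finitely many terms, $|u_n|>2$ for all $n$ (and $|T_n|>2$ under rule (M)), and each value of $C_n$ recurs infinitely often. Every limit point of $W_n/\|W_n\|$ has image $\C(1,\xi)^{\tp}$.

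\textsc{ii.} The matrices $W_0C_n$, $n\ge0$, have no common eigenvector. Indeed, they are proportional to matrices over $K$, and one of them is proportional to an integral matrix with determinant $\pm1$ and trace of modulus greater than $2$. The eigenvalues of the latter are units outside $K$, so its two eigenlines are conjugate over $K$. If one of them were common to all $W_0C_n$, both would be. All the products $W_nC_0$ would then preserve both lines, and $(1,\xi)^{\tp}$ would span one of them. Hence $\xi$ would be quadratic over $K$, which is excluded.

In particular, the $C_n$ span a space of dimension exactly $2$, and $C_n$ and $C_{n+1}$ are non-proportional for a syndetic set of $n$.

\textsc{iii.} Consider the equations $\tr(W_0Y)=0$ and $\tr(C_n^{-1}Y)=0$, $n\ge0$, in a matrix $Y$. They have a non-zero solution over $K$. If $xy^{\tp}\ne0$ were a solution, every $W_0C_n$ would preserve the line $\ker y^{\tp}$. So all non-zero solutions are invertible, and therefore they form a line. Thus $W_0$ is not in the span of the $C_n^{-1}$.

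Put $B=Y\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Since $W_0Y$ and $C_n^{-1}Y$ have trace zero, $W_0B$ and $B^{-1}C_n$ are symmetric. We replace $(W_n,C_n)$ by $(W_nB,B^{-1}C_n)$, which changes neither $W_nC_n$ nor \eqref{EqLin}. Finally,
\[
\frac{W_n}{u_0\cdots u_{n-1}}\longrightarrow W_0-\sum_{k\ge0}\frac{C_k^{-1}}{u_0\cdots u_k}.
\]
The limit is outside the span of the $C_n^{-1}$, and it represents the point $\xi$ of $Z$. It is good because $|u_n|\gg\|W_n\|$ and each value of $C_n$ recurs.
\end{proof}

\begin{remark}
For the Thue--Morse word, \eqref{EqS} holds for all $n\ge1$, with $S_1=\left(\begin{smallmatrix}ab&a+b\\a+b&-ab\end{smallmatrix}\right)$. Hence $S_1(1,\tau_{a,b})^{\tp}$ is proportional to $(1,\tau_{b,a})^{\tp}$, which is \eqref{EqSwap}.
\end{remark}

The line $L$ is secant or tangent to $Z$. After a change of basis, algebraic if the $C_n$ are, the polynomial $P$ of $C_n$ becomes $t^2+\lambda_n$ with $\lambda_n\neq0$, or $t+\lambda_n$, respectively. We obtain the \textbf{normal forms}
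\begin{align}
\text{secant:}\quad&\sigma_{C_n}(s,t)=\big(\lambda_nz^2,\;t(1+z)\big),&&z=\frac{s}{t^2+\lambda_n},&&L\cap Z=\{0,\infty\},\label{EqSec}\\
\text{tangent:}\quad&\sigma_{C_n}(s,t)=\big(-z^2/4,\;t+z/2\big),&&z=\frac{s}{t+\lambda_n},&&L\cap Z=\{\infty\}.\label{EqTan}
\end{align}
Write $\alpha=dt/t$ in the secant case and $\alpha=dt$ in the tangent case. Both formulas show that
\begin{equation}\label{EqForm}
\sigma_{C_n}^*\Omega=2\Omega,\qquad\text{where }\ \Omega:=\frac{ds}{s}\wedge\alpha.
\end{equation}

\section{Periodic Systems}

A \textbf{periodic system} is a periodic, non-constant sequence $(C_n)_{n\ge0}$ in $\cP\setminus Z$ such that the points $\adj C_n$ lie on a line $L$. Given a period $N$, not necessarily minimal, we write
\[
q:=2^N,\qquad\sigma^{(n)}:=\sigma_{C_{n-1}}\circ\cdots\circ\sigma_{C_0},\qquad f:=\sigma^{(N)},\qquad (s_n,t_n):=\sigma^{(n)}(s,t).
\]

Near a good point, $s_{n+1}/s_n^2$ is a holomorphic unit and $t_{n+1}-t_n=O(s_n)$. Choosing the logarithms of these units periodically in $n$, we may define
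\begin{equation}\label{EqBott}
\Phi:=\lim_{n\to\infty}t_n,\qquad w:=s\exp\Big(\sum_{n\ge0}2^{-n-1}\log\frac{s_{n+1}}{s_n^2}\Big),
\end{equation}
with uniform convergence. The functions $(w,\Phi)$ are local coordinates, $\Phi=t$ on $Z$, and
\[
f(w,\Phi)=(w^q,\Phi).
\]
We call them \textbf{B\"ottcher coordinates}, and we call the level curves of $\Phi$ \textbf{leaves}.

A unit $e$ with $e\circ f=e^q$ is constant. Indeed, it equals a root of unity $e_0$ on $Z$, and $\log(e/e_0)=q^{-n}\log(e/e_0)\circ f^n\to0$. Therefore $w$ is unique up to a $(q-1)$-th root of unity, and it continues analytically along every path of good points. For the same reason, the shifted system $(C_{n+k})_{n\ge0}$ has B\"ottcher coordinates in which $\sigma^{(k)}$ is $(w,\Phi)\mapsto(w^{2^k},\Phi)$. In normal form, near a good point outside $L$,
\begin{equation}\label{EqOmega}
\Omega=\frac{dw}{w}\wedge\Phi^*\alpha,
\end{equation}
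since the quotient of the two sides is $f$-invariant by \eqref{EqForm} and equals $1$ on $Z$.

\begin{lemma}\label{LemLeaf}
The leaf through a good point outside $L$ is not contained in an algebraic curve.
\end{lemma}

\begin{proof}
Let $D$ be an irreducible curve containing the leaf through a good point. We show that $D=L$. Let $\widetilde D$ be the normalization of $D$ and let $S\subset\widetilde D$ be the finite set lying over $Z$. Since $f$ maps the leaf into itself, it induces a surjective map $\tilde f:\widetilde D\to\widetilde D$. We have $\tilde f^{-1}(S)\subseteq S$, because $f$ preserves $\cP\setminus Z$. Hence $\tilde f$ permutes $S$ and is totally ramified at each of its points. The ramification index on the given leaf is $q$, so $\deg\tilde f=q$. The Riemann--Hurwitz formula gives $\#S\le2$. Thus $\tilde f^2$ fixes each $p\in S$ and multiplies orders of vanishing at $p$ by $q^2$.

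Let $d_n$ be the order at $p$ of the pull-back of $Z$ by $\sigma^{(n)}:\widetilde D\to\cP$. As $\det(WCW)=\det(W)^2\det C$, we have $d_{n+1}\le2d_n$. When $d_n>0$, equality means that $\omega=\sigma^{(n)}(p)$ satisfies $\omega C_n\omega=\tr(\omega C_n)\omega\ne0$. But $d_{n+2N}=q^2d_n$, so equality always holds. Hence all the $\sigma^{(n)}(p)$ are one good point $\omega_p$.

Choose a basis with $\omega_p=W(0,0)$. At $p$ we have $t_{n+2N}=t_n+O(s_n)$, while the order of $t_{n+2N}$ is $q^2$ times that of $t_n$. This forces $t_n=O(s_n)$.

Let $\ell\ne0$ be a linear form vanishing at the one or two points $\omega_p$. The rational function $(\ell^2/\det)\circ\sigma^{(n)}$ is regular on $\widetilde D\setminus S$, and we have just seen that it vanishes on $S$. So it is zero for every $n$. Thus $D=\{\ell=0\}$, and \eqref{EqSigma} gives $\ell(\adj C_n)=0$ for all $n$.
\end{proof}

We now expand $w$ and $\Phi$ near $L\cap Z$. The expansions will be used through the following observation.

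\begin{lemma}\label{LemRestr}
Let $\mathcal F$ be a field of meromorphic germs at the origin of the $(z,r)$-plane, of transcendence degree at most $2$ over $\C$. Suppose that some non-zero $g_0\in\mathcal F$ vanishes on $r=0$. If $g_1,g_2\in\mathcal F$ have no pole along $r=0$, then their restrictions to $r=0$ are algebraically dependent.
\end{lemma}

\begin{proof}
There is a relation $\sum_kR_k(g_1,g_2)g_0^k=0$ with polynomials $R_k$. Dividing by a power of $g_0$, we may assume $R_0\neq0$. Now put $r=0$.
\end{proof}

A power series $F$ is a \emph{Mahler function} if $F(x),F(x^q),F(x^{q^2}),\ldots$ span a finite-dimensional space over $\C(x)$ for some integer $q\ge2$.

\begin{theorem}[B. Rand\'e, see \cite{bcr}, Theorem 2]\label{ThRande}
A Mahler function in $\C[[x]]$ is rational or has the unit circle as a natural boundary.
\end{theorem}

\paragraph{\S\ The secant case.}
The point $t=0$ is good. On the line $t=0$ we have $s_{n+1}=s_n^2/\lambda_n$, so there $w$ equals a constant multiple $x$ of $s$. On this line $s_n/\lambda_n=\eps_nx^{2^n}$, where $(\eps_n)$ is periodic and
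\begin{equation}\label{EqEps}
\eps_{n+1}=\eps_n^2\,\lambda_n/\lambda_{n+1}.
\end{equation}
Call a periodic sequence in $\C^*$ \emph{admissible} if $\eps_{n+1}\ne\eps_n^2$ for some $n$. Ours is admissible, since $(\lambda_n)$ is not constant. From \eqref{EqSec} and \eqref{EqBott} we get
\begin{equation}\label{EqExpSec}
\Phi=F(x)\,t+O(t^3),\qquad w=x\big(1-H(x)\,t^2+O(t^4)\big),
\end{equation}
where
\[
F(x)=\prod_{n\ge0}\big(1+\eps_nx^{2^n}\big),\qquad H(x)=\sum_{n\ge0}\frac{1}{2^n\lambda_n}\prod_{k<n}\big(1+\eps_kx^{2^k}\big)^2.
\]

\begin{lemma}\label{LemSec}
\begin{enumerate}[i.]
\item The unit circle is a natural boundary for $F$ and for $H$.
\item Let $F,\widetilde F$ be the products attached to admissible sequences $\eps,\tilde\eps$, and let $d,\tilde d\in\N$ be odd and coprime. If $F(x^d)/\widetilde F(x^{\tilde d})$ is algebraic, then $d=\tilde d=1$ and $\eps=\tilde\eps$.
\end{enumerate}
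\end{lemma}

\begin{proof}
We start with a claim. Let $(R_n)$ be a periodic sequence of rational functions such that every pole of $R_{n+1}(x^2)$ in $\C^*\setminus\{-1/\eps_n\}$ is a pole of $R_n$. Then no $R_n$ has a pole in $\C^*$.

Indeed, the numbers $h_n$ of distinct poles in $\C^*$ satisfy $h_n\ge2h_{n+1}-1$. By periodicity, they are all $0$ or all $1$. In the second case, the square roots of the pole $\pi_{n+1}$ are $\pi_n$ and $-1/\eps_n$. So $\pi_n=1/\eps_n$ and $\eps_{n+1}=\eps_n^2$ for all $n$, against admissibility.

\textsc{i.} The functions $F_n,H_n$ of the shifted sequences satisfy
\[
F_n(x)=(1+\eps_nx)F_{n+1}(x^2),\qquad H_n(x)=\lambda_n^{-1}+\tfrac12(1+\eps_nx)^2H_{n+1}(x^2).
\]
By periodicity, $F$ and $H$ are Mahler functions. If $F$ were rational, every $F_n$ would be rational, hence a polynomial by the claim. Their degrees would decrease strictly with $n$, which is absurd. The same holds for $H$, and Theorem \ref{ThRande} applies.

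\textsc{ii.} The quotient $Q$ is an algebraic Mahler function, so it is rational. Suppose first that $d=\tilde d=1$. The rational functions $Q_n=F_n/\widetilde F_n$ satisfy
\[
Q_n(x)=\frac{1+\eps_nx}{1+\tilde\eps_nx}\,Q_{n+1}(x^2),\qquad Q_n(0)=1.
\]
The claim, applied to $Q_n$ and to $1/Q_n$, gives $Q_n=1$ for all $n$. Hence $\eps=\tilde\eps$.

In general, let $\zeta$ be a primitive $d$-th root of unity. Since $Q(x)/Q(\zeta x)$ is rational, so is $\widetilde F(\zeta^{\tilde d}x)/\widetilde F(x)$. The numerator is attached to the sequence $(\tilde\eps_n\zeta^{\tilde d2^n})$, which is periodic because $d$ is odd, and admissible. The previous case gives $\zeta^{\tilde d}=1$, so $d=1$. Likewise $\tilde d=1$.
\end{proof}

\paragraph{\S\ The tangent case.}
Near $t=\infty$ we use the coordinates $(x,r)$ given by
\[
\frac{s}{t^2}=\frac{-4x}{(1+x)^2},\qquad\frac1t=r\,\frac{1-x}{1+x}.
\]
By \eqref{EqTan}, each $\sigma_{C_n}$ is holomorphic at $(x,r)=(0,0)$. It multiplies $r$ by $1+O(x)$ and sends $x$ to $x^2$ times a unit. Thus the construction \eqref{EqBott} applies to $(x,r)$, and $(w,1/\Phi)$ are holomorphic coordinates near that point.

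For a bounded sequence $\eta=(\eta_k)_{k\ge0}$, with $\eta_{-1}=0$, and for $x=e^{-2\theta}$ in the unit disc, put
\[
G_\eta(x):=\sum_{k\ge0}\frac{\eta_k}{\sinh(2^{k+1}\theta)}=2\sum_{n\geq1}\eta_{v(n)}x^n=2\sum_{k\ge0}(\eta_k-\eta_{k-1})\frac{x^{2^k}}{1-x^{2^k}}.
\]
For $|z|=1$, dominated convergence gives
\begin{equation}\label{EqRes}
\res_\eta(z):=\lim_{\varrho\to1^-}(1-\varrho)G_\eta(\varrho z)=
\begin{cases}\sum_{k\ge h}2^{1-k}(\eta_k-\eta_{k-1})&\text{if $z$ has order $2^h$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
If $\eta$ is not ultimately constant, the first value is non-zero for infinitely many $h$. The unit circle is then a natural boundary for $G_\eta$.

\begin{lemma}\label{LemTan}
There are $\mu\in\C$, a root of unity $\zeta$ of odd order, and a function $H$ with the unit circle as a natural boundary, such that
\begin{equation}\label{EqExpTan}
\Phi=\frac1r+G_\lambda(x)+O(r),\qquad w=\zeta x\exp\big(-2\mu r+2H(x)r^2+O(r^3)\big).
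\end{equation}
\end{lemma}

\begin{proof}
The point $(x,r)$ is represented by $\left(\begin{smallmatrix}r\sinh\theta&\cosh\theta\\ \cosh\theta&r^{-1}\sinh\theta\end{smallmatrix}\right)$, and $C_n$ by $M(2\lambda_n)$. So \eqref{EqSigma} becomes
\begin{align*}
\cosh\theta_{n+1}&=\cosh2\theta_n+\lambda_nr_n\sinh2\theta_n,\\
r_{n+1}\sinh\theta_{n+1}&=r_n\sinh2\theta_n+\lambda_nr_n^2(\cosh2\theta_n-1).
\end{align*}
Expanding in $r_n$, we find
\[
\theta_{n+1}=2\theta_n+\lambda_nr_n-\tfrac12\lambda_n^2r_n^2\coth2\theta_n+O(r_n^3),\qquad
\frac1{r_{n+1}}=\frac1{r_n}+\frac{\lambda_n}{\sinh2\theta_n}+O(x_nr_n).
\]
As $\Phi=\lim1/r_n$, the second formula gives the expansion of $\Phi$. Next, $w=\zeta x\exp\big(-\sum_n2^{-n}(\theta_{n+1}-2\theta_n)\big)$ with $\zeta^{q-1}=1$. We substitute
\[
r_n=r-r^2\sum_{k<n}\frac{\lambda_k}{\sinh(2^{k+1}\theta)}+O(r^3),\qquad
\coth(2^{n+1}\theta)=1+\sum_{k>n}\frac1{\sinh(2^{k+1}\theta)}.
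\]
This yields the expansion of $w$, with $\mu=\sum_n2^{-n-1}\lambda_n$ and with $H$ equal to a constant plus $G_\eta$, where
\[
\eta_k=\lambda_k\sum_{n>k}2^{-n-1}\lambda_n+\frac12\sum_{n<k}2^{-n-1}\lambda_n^2.
\]
A subtraction shows that
\[
\eta_{k+1}-\eta_k=(\lambda_{k+1}-\lambda_k)\sum_{n\ge k+2}2^{-n-1}(\lambda_n-\lambda_k).
\]
This is non-zero when $\lambda_k$ is a vertex of the convex hull of all the $\lambda_n$ and $\lambda_{k+1}\ne\lambda_k$. There are infinitely many such $k$, so $\eta$ is not ultimately constant.
\end{proof}

\begin{corollary}\label{CorSlope}
For every periodic system, the function $\partial_tw/\partial_sw$ is transcendental over $\C(s,t)$.
\end{corollary}

\begin{proof}
An algebraic equation for it would persist under analytic continuation and under algebraic changes of coordinates. By \eqref{EqExpSec} and \eqref{EqExpTan}, respectively,
\[
\frac{\partial_tw}{x\,\partial_xw}=-2H(x)t+O(t^3),\qquad\frac{\partial_rw}{x\,\partial_xw}=-2\mu+4H(x)r+O(r^2).
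\]
In either case Lemma \ref{LemRestr} would make $H$ algebraic.
\end{proof}

\section{Invariant Varieties}

In this section we consider periodic systems $(C_{j,n})_{n\ge0}$, $1\le j\le m$, with a common period. From now on a single index, as in $w_j$, $t_j$ or $F_j$, refers to the $j$-th system. We say that a variety $V\subseteq\cP^m$ \textbf{links} the system $j$ to the system $l\ne j$ if, for some $k\in\N_0$ and $A\in\GL_2(\C)$,
\begin{equation}\label{EqLink}
W_l=A\,\sigma_j^{(k)}(W_j)\,A^{\tp}\ \text{ on }V\cap(\cP\setminus Z)^m,\qquad \forall n\in\N_0\quad C_{j,n+k}=A^{\tp}C_{l,n}A.
\end{equation}

\begin{theorem}\label{ThInv}
Let $V\subsetneq\cP^m$ be an irreducible closed subvariety. Assume that $V\cap(\cP\setminus Z)^m$ is non-empty and is mapped into itself by $f=f_1\times\cdots\times f_m$. Assume also that $V$ contains a point $\omega$ whose coordinates $\omega_j$ are good points of $Z\setminus L_j$. Then $m\ge2$ and $V$ links two of the systems.
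\end{theorem}

The heart of the proof is a rigidity statement for two systems.

\begin{proposition}\label{PropRigid}
Take two periodic systems in normal form, with B\"ottcher coordinates near good points $\phi_1\notin L_1$ and $\phi_2\notin L_2$. Let $\rho$ be a local biholomorphism with $\rho(\phi_1)=\phi_2$, let $d_1,d_2\in\N$ be coprime, and let $c\in\C^*$. Suppose that an irreducible algebraic surface $\Sigma\subset\cP\times\cP$ contains the points
\begin{equation}\label{EqParam}
(w_1,\Phi_1,w_2,\Phi_2)=(z^{d_1},\,\phi,\,cz^{d_2},\,\rho(\phi))
\end{equation}
for all $(z,\phi)$ near $(0,\phi_1)$. Then $|c|=1$. If $c=1$, then $\Sigma$ links one of the systems to the other.
\end{proposition}

\begin{proof}
If $2^k$ is the exact power of $2$ dividing, say, $d_2$, we apply $\sigma_1^{(k)}$ to the first factor, shift the first system and replace $z^{2^k}$ by $z$. So we may assume that $d_1$ and $d_2$ are odd.

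The points \eqref{EqParam} are Zariski dense in $\Sigma$. By \eqref{EqOmega}, the rational function $\Omega_2/\Omega_1$ on $\Sigma$ equals $(d_2/d_1)\,\rho^*\alpha_2/\alpha_1$ at these points, so it depends only on $\phi$. If it were not constant, the curves $\phi=\text{const}$ would lie in algebraic curves, contrary to Lemma \ref{LemLeaf}. Hence $\rho^*\alpha_2=\beta\alpha_1$ for some $\beta\in\C^*$.

Putting $z=0$, we see that the graph of $\rho$ lies in the proper subvariety $\Sigma\cap(Z\times Z)$ of $\Sigma$. So $\rho$ is algebraic. Since the logarithm is not, both systems are of the same kind. In the secant case $\rho(\phi)=\gamma\phi^\beta$ with $\beta\in\Q$, and in the tangent case $\rho$ is affine.

The parametrization \eqref{EqParam} continues analytically along any path on which $\phi$ and $\rho(\phi)$ are good, finite and, in the secant case, non-zero. Its image stays in $\Sigma$. We use this to move $\phi$ towards $L_1$.

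\paragraph{\S\ First case: both systems are secant.}
The change of basis $t\mapsto1/t$ on $Z$ preserves the shape of \eqref{EqSec}, so we may assume $\beta=e_2/e_1$ with $e_1,e_2\in\N$. Move $\phi$ close to $0$ and write $\Phi_1=r^{e_1}$, $\Phi_2=\gamma r^{e_2}$. Then $x_1,t_1,x_2,t_2$ are holomorphic functions of $(z,r)$ near the origin, and they generate a field of transcendence degree $2$. The function $t_j$ vanishes to order exactly $e_j$ along $r=0$. On that line, $x_1=z^{d_1}$ and $x_2=cz^{d_2}$.

From $w_2^{d_1}=c^{d_1}w_1^{d_2}$ and \eqref{EqExpSec} we get
\begin{equation}\label{EqKey}
\frac{x_2^{d_1}}{c^{d_1}x_1^{d_2}}-1=d_1H_2(x_2)t_2^2-d_2H_1(x_1)t_1^2+O\big(|t_1|^4+|t_2|^4\big).
\end{equation}
If $e_1<e_2$, we divide by $t_1^2$, and Lemma \ref{LemRestr} shows that $H_1$ is algebraic. This contradicts Lemma \ref{LemSec}. In the same way $e_2<e_1$ is impossible, so $e_1=e_2$.

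Now $t_2/t_1$ restricts to $\gamma F_1(z^{d_1})/F_2(cz^{d_2})$ on $r=0$, so this quotient is algebraic. The natural boundaries of its numerator and its denominator must then coincide, which means $|c|=1$.

Let $c=1$. By Lemma \ref{LemSec}, $d_1=d_2=1$ and the two sequences $(\eps_n)$ agree. By \eqref{EqEps}, $\lambda_{2,n}/\lambda_{1,n}$ is constant. A change of basis $(s,t)\mapsto(\kappa^2s,\kappa t)$ multiplies every $\lambda_n$ by $\kappa^2$ and does not alter $x$ or $(\eps_n)$. After such a change the two systems are equal, and so are their B\"ottcher coordinates, since $x=s/(\lambda_0\eps_0)$ in both. Dividing \eqref{EqKey} by $t_1^2$, we find that $(\gamma^2-1)H_1$ is algebraic. Thus $\gamma=\pm1$, and the sign of $\kappa$ can be chosen so that $\gamma=1$. Then $\Sigma$ is the diagonal.

\paragraph{\S\ Second case: both systems are tangent.}
An affine change of $t$ preserves the shape of \eqref{EqTan}, so we may assume $\rho(\phi)=\phi$. Move $\phi$ close to $\infty$ and write $\phi=1/r$. Then $x_1,r_1,x_2,r_2$ are holomorphic functions of $(z,r)$ near the origin, and they generate a field of transcendence degree $2$. By \eqref{EqExpTan}, $r_j=r+O(r^2)$. On $r=0$ we have $x_1=\zeta_1z^{d_1}$ and $x_2=c\zeta_2z^{d_2}$, where $\zeta_1,\zeta_2$ are roots of unity of odd order. The function $1/r_1-1/r_2$ restricts to
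\[
G_{\lambda_2}(c\zeta_2z^{d_2})-G_{\lambda_1}(\zeta_1z^{d_1}),
\]
which is therefore algebraic. Comparing natural boundaries gives $|c|=1$.

Let $c=1$. An algebraic function is locally bounded outside a finite set, so
\[
d_1^{-1}\res_{\lambda_1}(\zeta_1z^{d_1})=d_2^{-1}\res_{\lambda_2}(\zeta_2z^{d_2})
\]
for all but finitely many $z$ on the unit circle. Take $z=yy'$, where $\zeta_1y^{d_1}=1$ and $y'$ has order $2^h$. By \eqref{EqRes}, the left side is non-zero for infinitely many $h$. As $y$ has odd order, we must have $\zeta_2y^{d_2}=1$. By symmetry these two equations in $y$ have the same solutions, so $d_1=d_2=1$ and $\zeta_1=\zeta_2$. Now $G_{\lambda_2-\lambda_1}$ is algebraic, so the periodic sequence $\lambda_{2,n}-\lambda_{1,n}$ is a constant $\delta$.

Replace $t_2$ by $t_2+\delta$, which does not alter $x_2$ on $r=0$. The two systems and their B\"ottcher coordinates are now the same, and on $\Sigma$ we have $w_2=w_1$ and $\Phi_2=\Phi_1+\delta$. By \eqref{EqExpTan}, these equations give first $x_2/x_1=1+O(r^2)$ and $r_2-r_1=-\delta r^2+O(r^3)$, and then
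\[
\frac{x_2}{x_1}-1-2\mu(r_2-r_1)=-2H(x_1)(r_2^2-r_1^2)+O(r^4)=4\delta H(x_1)r^3+O(r^4).
\]
Divide by $r_1^3$. Lemma \ref{LemRestr} shows that $\delta H$ is algebraic, so $\delta=0$ and $\Sigma$ is the diagonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThInv}]
The hypotheses pass to the proper images of $V$ under coordinate projections. By induction on $m$, we may assume that every projection $V\to\cP^{m-1}$ which forgets one factor is onto. Put the systems in normal form. Let $U$ be a small polydisc around $\omega$ in the coordinates $w=(w_1,\ldots,w_m)$ and $\Phi=(\Phi_1,\ldots,\Phi_m)$. The map $f(w,\Phi)=(w^q,\Phi)$ sends $V\cap U$ into itself.

\textsc{i.} We show that $V$ contains a product of full dimension. The germ of $f$ at $\omega$ is finite, so it maps each irreducible component of the analytic germ of $V$ onto such a component. After replacing the period by a multiple, it fixes one of them. Let $S$ be the connected manifold formed by the smooth points with $w_1\cdots w_m\ne0$ of an irreducible representative of that component. Put
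\[
\cL:=\{\nu\in\Z^m: w^\nu\text{ is constant on }S\},
\]
and call the constant $\chi(\nu)$. The group $\Z^m/\cL$ is torsion-free, and $\chi(\nu)^q=\chi(\nu)$ by invariance. Let $\T$ be the set of $w\in(\C^*)^m$ in the polydisc such that $w^\nu=\chi(\nu)$ for all $\nu\in\cL$.

By Baire's theorem, the points $(w,\phi)\in S$ with $|w^\nu|\ne1$ for all $\nu\notin\cL$ are dense in $S$. Fix one of them, and let $g=\sum_{\nu\in\N_0^m}g_\nu(\Phi)w^\nu$ be holomorphic on $U$ and zero on $V$. Group the terms according to the class of $\nu$ modulo $\cL$. Choosing one representative $\nu$ in each class, we get
\[
\forall n\in\N_0\qquad0=g(w^{q^n},\phi)=\sum_{\nu}\gamma_\nu\,(w^\nu)^{q^n},\qquad\gamma_\nu:=\sum_{\nu'\equiv\nu}g_{\nu'}(\phi)\chi(\nu'-\nu).
\]
The numbers $|w^\nu|$ are distinct and tend to $0$, and $\sum|\gamma_\nu w^\nu|<\infty$. If some $\gamma_\nu$ were non-zero, the one with the largest $|w^\nu|$ would dominate as $n\to\infty$. So they all vanish, and $g$ is zero on $\T\times\{\phi\}$.

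By continuity, $S\subseteq\T\times\Phi(S)\subseteq V$. Take a small open part of $S$ on which $\Phi$ has constant rank, and let the manifold $Y$ be its image. Then
\[
\T\times Y\subseteq V,\qquad\dim\T+\dim Y=\dim V.
\]
Every non-empty open subset of $\T\times Y$ is Zariski dense in $V$. Hence each projection that forgets one factor is a submersion at a general point of $\T\times Y$. It follows that $\T$ and $Y$ have codimension at most $1$ in $\C^m$. If one of them is a hypersurface, then at a general point all partial derivatives of its local equation are non-zero.

\textsc{ii.} Suppose that $\T$ is open. Then $Y$ is a hypersurface, and a general fibre of the projection that forgets the first factor is an algebraic curve containing a leaf near $\omega_1$. This contradicts Lemma \ref{LemLeaf}.

So $\cL=\Z\nu$, where $\nu$ is primitive and has no zero entry. Since $|w^\nu|=1$ on $S$, and $S$ accumulates at $w=0$, the entries have both signs. Thus $m\ge2$, and we may assume $\nu_1>0>\nu_2$.

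Suppose that $Y$ is open. Then the general fibres of the same projection are curves, and inside $\T\times Y$ they are level curves of $w_1$. Their slope $ds_1/dt_1$ is a rational function on $V$. On an open set it equals $-\partial_tw_1/\partial_sw_1$, a function of $(s_1,t_1)$ alone. Rational functions with dependent differentials are algebraically dependent, so this contradicts Corollary \ref{CorSlope}.

\textsc{iii.} Both $\T$ and $Y$ are therefore hypersurfaces. Let $d_1,d_2\in\N$ be coprime with $d_1\nu_1+d_2\nu_2=0$. Take a general point of $\T\times Y$ and freeze its coordinates with index $j\ge3$. The corresponding fibre of $V$ is an algebraic surface. It contains a family \eqref{EqParam}, where $\rho$ is given by the equation of $Y$ and
\[
c^{\nu_2}\prod_{j\ge3}w_j^{\nu_j}=\chi(\nu).
\]
If $m\ge3$, we can choose the point so that $|c|\ne1$, against Proposition \ref{PropRigid}. Hence $m=2$. As $\nu$ is primitive and $\chi(\nu)^{q-1}=1$, we may multiply $w_1$ and $w_2$ by powers of $\chi(\nu)$ to achieve $\chi(\nu)=1$. Then we can take $c=1$, and Proposition \ref{PropRigid} finishes the proof.
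\end{proof}

\section{Algebraically Independent Numbers}

We can now treat doubling sequences, periodic or not.

\begin{theorem}\label{ThSeq}
Let $(W_{j,n},C_{j,n})_{n\ge0}$, $1\le j\le m$, be doubling sequences over a number field $K$ whose limits $\xi_1,\ldots,\xi_m\in\C$ are algebraically dependent, and let $R\in\N$. Then there are $j\ne l$, $k\in\N_0$ and $A\in\GL_2(K)$ such that
\begin{equation}\label{EqMerge}
W_{l,n}=AW_{j,n+k}A^{\tp},\qquad C_{j,n+k}=A^{\tp}C_{l,n}A
\end{equation}
hold in $\cP$ for all $n$ in infinitely many blocks of $R$ consecutive integers. In particular, $m\ge2$, and $\xi_j$ and $\xi_l$ lie in the same orbit of $\PGL_2(K)$.
\end{theorem}

\subsection{Preliminary Results}

Write $\bW_n=(W_{1,n},\ldots,W_{m,n})$. The \emph{instructions} at time $n$ are the tuple $(C_{1,n},\ldots,C_{m,n})$, which takes finitely many values.

\begin{lemma}\label{LemMahler}
Under the hypotheses of Theorem \ref{ThSeq}, the points $\bW_n$ are not Zariski dense in $\cP^m$.
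\end{lemma}

\begin{proof}
Enlarging $K$, we put the sequences in normal form. Their limits are finite and satisfy $Q(\xi_1,\ldots,\xi_m)=0$ for some non-zero polynomial $Q$ over $K$.

\textsc{i.} Consider one of the sequences. Let $\Delta(t)$ be the product of its distinct polynomials $P$, and use the coordinates $t$ and $y=s/\Delta(t)^2$. Fix $B\ge2\deg\Delta$, the same for all the sequences. Give $t$ weight $1$ and $y$ weight $-B$, and say that a series in $K[t][[y]]$ has weight at most $e$ if all its monomials do. By \eqref{EqCoord}, one step sends $(t,y)$ to
\[
t^*=t+y\Delta\cdot\frac{\Delta P'}{2P},\qquad y^*=\det(C)\,y^2\Big(\frac{\Delta}{P}\Big)^2\Big(\frac{\Delta(t^*)}{\Delta(t)}\Big)^{-2}.
\]
By Taylor's formula, $\Delta(t^*)/\Delta(t)$ lies in $1+yK[t,y]$ and has weight at most $0$. So $t^*$ has weight at most $1$, and $y^*\in yK[t][[y]]$ has weight at most $-B$. These properties survive composition. Thus, after any number of steps, the new $t$ is a series of weight at most $1$ which is congruent to $t$ modulo $y$.

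\textsc{ii.} Now let $t$ and $y$ stand for the $m$-tuples of these coordinates. Take $\Gamma,D,J\in\N$ with $2^J\ge\Gamma D$, and fix a string of $J$ instructions. Let $E(t,y)$ be the value of $Q$ at the $t$-coordinates reached after following it. This function is holomorphic near $(\xi_1,\ldots,\xi_m,0,\ldots,0)$, has weight at most $\deg Q$, and satisfies $E(t,0)=Q(t)\ne0$.

We look for $\Pi_0,\ldots,\Pi_D\in K[t,y]$ of degree at most $D$, not all zero, such that $\sum_k\Pi_kE^k$ vanishes to order $\Gamma D$ in $y$. There are $\gg D^{2m+1}$ unknown coefficients. The sum has weight $O(D)$, so there are $O((\Gamma D)^{2m})$ linear conditions. The implied constants do not depend on $\Gamma$, $D$, $J$ or the string. Hence a solution exists when $D$ is large in terms of $\Gamma$.

Let $\Pi=\Pi_h$ be the first non-zero polynomial. Since $E$ has order $0$ in $y$, the function $\Pi+\sum_{k>h}\Pi_kE^{k-h}$ still vanishes to order $\Gamma D$.

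\textsc{iii.} Let $n$ be a large time which is followed by our string, and let $\epsilon_n=\max_j|s_{j,n}|$. By \eqref{EqSpeed},
\[
|E(\bW_n)|=|Q(t_{1,n+J},\ldots,t_{m,n+J})-Q(\xi_1,\ldots,\xi_m)|\ll\epsilon_n^{2^J}\le\epsilon_n^{\Gamma D}.
\]
Therefore $|\Pi(\bW_n)|\ll\epsilon_n^{\Gamma D}\le\exp(-c_1\Gamma D2^n)$. The maps $\sigma_C$ are quadratic, so the coordinates of $\bW_n$ have logarithmic height $O(2^n)$. By Liouville's inequality, $\Pi(\bW_n)=0$ or $|\Pi(\bW_n)|\gg\exp(-c_2D2^n)$. Here $c_1,c_2>0$ depend only on the sequences and on $K$.

Choose $\Gamma>c_2/c_1$, then $D$, then $J$. We get $\Pi(\bW_n)=0$ for all large $n$ followed by the string. There are finitely many strings, and the product of their polynomials $\Pi$ vanishes at all but finitely many $\bW_n$.
\end{proof}

\subsection{Proof of Theorem \ref{ThSeq}}

Let $X\ne\cP^m$ be the Zariski closure of the points $\bW_n$. Let $d\ge1$ be its dimension and $h$ the number of its irreducible components of dimension $d$, and let $V_0$ be one of them. Fix a large integer $R'$. There is a string of $hR'$ instructions such that the points $\bW_n\in V_0$ followed by this string are Zariski dense in $V_0$. Call $\cN$ the infinite set of these times $n$.

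For $0\le e\le hR'$, let $V_e$ be the Zariski closure of $\{\bW_{n+e}:n\in\cN\}$. It is the closure of the image of $V_0$ under the first $e$ instructions, so it is irreducible. It has dimension $d$, since these maps have finite fibres near the limit $\omega=(\xi_1,\ldots,\xi_m)$ of $\bW_n$. Thus $V_e$ is a component of $X$, and $V_e=V_{e'}$ for two multiples $e<e'$ of $R'$.

Repeat periodically the instructions from position $e$ to position $e'-1$. If $R'$ is large, each of the $m$ resulting sequences is non-constant, by the second point of Definition \ref{DefSeq}. So we have $m$ periodic systems with the original lines $L_j$. The variety $V_e$ is invariant under them and contains $\omega$. Theorem \ref{ThInv} provides $j,l,k,A$ as in \eqref{EqLink}.

Along $n\in\cN+e$ we have $\log|s_{l,n}|/\log|s_{j,n}|\to2^k$. By \eqref{EqSpeed}, $k$ is bounded by a number $k_0$ that does not depend on $R'$. Take $R'\ge k_0+R$. After each time in $\cN+e$, the periodic instructions agree with the true ones for at least $k+R$ steps. Hence \eqref{EqMerge} holds on the block of length $R$ starting at that time. In the limit, $A$ sends $\xi_j$ to $\xi_l$.

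By the case $m=1$ of Theorem \ref{ThInv}, $V_e$ projects onto the $j$-th factor. So the $K$-points $W_{j,n+k}$, $n\in\cN+e$, are Zariski dense in $\cP$, and $W\mapsto AWA^{\tp}$ sends them to $K$-points. This projective map is then defined over $K$, and so is its restriction to $Z$. Hence $A$ is proportional to a matrix over $K$. \qed

\subsection{Proofs of Theorem \ref{ThMain} and its Corollaries}

\begin{proof}[Proof of Theorem \ref{ThMain}]
Deleting a prefix does not change the orbit of a number, and the complex conjugate of a doubling sequence is a doubling sequence. Apply Proposition \ref{PropCF} and Theorem \ref{ThSeq}. The converse is clear.
\end{proof}

For the Thue--Morse word, let $A_n,B_n,S_n,T_n$ be as in the proof of Proposition \ref{PropCF}, indexed so that $A_0=M(a)$ and $B_0=M(b)$. Put $\kappa_n=T_{n+1}-T_n^2+2$. A direct computation and \eqref{EqS} give, for $n\ge1$,
\begin{equation}\label{EqTrace}
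T_1=ab+2,\quad\kappa_1=(a-b)^2,\quad T_{n+2}-2=T_n^2(T_{n+1}-2),\quad\kappa_{n+1}=-(T_{n+1}-2)\kappa_n.
\end{equation}
The matrix $W_nC_n$ is proportional to $A_nS_n=A_nB_n-I$, so
\[
\tr(W_nC_n)^2/\det(W_nC_n)=2-T_{n+1}.
\]
Under \eqref{EqMerge}, $W_{l,n}C_{l,n}$ and $W_{j,n+k}C_{j,n+k}$ are conjugate up to scalars. Theorem \ref{ThSeq} with $R=2$ and the recurrence \eqref{EqTrace} thus give the following.
\begin{equation}\label{EqCrit}
\parbox{0.8\textwidth}{Among algebraically dependent Thue--Morse continued fractions, there are two whose sequences $(T_n)$ ultimately agree up to a shift.}
\end{equation}

Conversely, two such numbers are related by a M\"obius transformation with algebraic coefficients. Indeed, the commutator of $A_n$ and $B_n$ has trace $2+(T_{n+1}-2)\kappa_n\ne2$. By Fricke's classical theorem, $T_n$ and $T_{n+1}=\tr(A_nB_n)$ then determine the pair $(A_n,B_n)$ up to conjugation.

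\begin{proof}[Proof of Corollary \ref{CorTM}]
Suppose that the traces $T_n$ of a pair $a<b$ and $T'_n$ of a pair $c<d$ satisfy $T'_n=T_{n+k}$ for some $k\ge0$ and all large $n$. All the traces are at least $4$, so \eqref{EqTrace} can be solved backwards, and the equality holds for all $n\ge1$. If $k=0$, then $ab=cd$ and $b-a=d-c$, so the pairs are equal.

Let $k\ge1$. By \eqref{EqTrace}, $\kappa_{n+2}=T_n^2(T_{n+1}-2)^2\kappa_n$, so $\kappa_n$ is a positive square for odd $n$ and negative for even $n$. As $\kappa_{k+1}=(d-c)^2$, $k$ is even. Write $x=T_{k-1}$, $y=T_k-2$ and $\kappa_{k-1}=e^2$ with $e\in\N$. Then $cd=x^2y$ and $d-c=xye$, so
\[
c^2=xy(x-ce).
\]
This gives $c<x$ and $c^2\ge xy$, hence $y<x$. But $y=x^2-4+e^2>x$. So $k\ge1$ is impossible, and \eqref{EqCrit} concludes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorToeplitz}]
These words follow rule (T) with $U_0=c_0$ and $X_n=c_{n+1}$. They are not ultimately periodic, by \eqref{EqRes}. The matrices $M(U_n)$ are already symmetric, and the forms attached to $M(a)$ and $M(b)$ vanish on $Z$ at $\{-a/2,\infty\}$ and $\{-b/2,\infty\}$.

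If the numbers were dependent, Theorem \ref{ThSeq} with a large $R$ would give a M\"obius transformation that sends one of them to another and permutes these two pairs. Such a map is the identity or $t\mapsto-(a+b)/2-t$. Neither is possible, because the numbers are distinct and positive.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorHCF}]
If $\Re(\zeta)$ and $\Im(\zeta)$ are dependent, so are $\zeta$ and $\overline\zeta$. By Theorem \ref{ThMain}, there is a non-trivial linear relation over $\Q(i)$ among $1,\zeta,\overline\zeta,|\zeta|^2$. Its real or its imaginary part is the equation of a rational line or circle.

Let $\zeta=\tau_{a,b}$. By \eqref{EqCrit} and its converse, $\zeta$ and $\overline\zeta$ are dependent if and only if $\overline{T_n}=T_{n+k}$ for some $k\in\Z$ and all large $n$. As $|T_n|\to\infty$, this means that $T_n$ is ultimately real. By \eqref{EqTrace}, this holds if $T_1^2$ and $\kappa_1$ are real.

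Conversely, suppose that $T_{n+1}$ and $T_{n+2}$ are real for some $n\ge1$. No $T_k$ with $k\geq1$ is $0$ and no $T_k$ with $k\ge2$ is $2$, for otherwise the sequence would be ultimately $2$. So $T_n^2$ is real. If $n\ge2$ and $T_n=iy$ with $y\in\Z\setminus\{0\}$, then $\sqrt{y^2+4}=|T_{n+1}-2|/|T_{n-1}|^2$ would be rational, which is false. By descending induction, $T_2$ and $T_1^2$ are real, and so is $\kappa_1$.
\end{proof}

\section{Further results}

Theorem \ref{ThMain} shows that arithmetic operations destroy the doubling structure. Let $\mathcal D$ be the set of numbers whose regular or Hurwitz continued fraction is a doubling word.

\begin{corollary}
Let $\xi,\eta\in\mathcal D$.
\begin{enumerate}[i.]
\item If $g$ is a rational function of degree at least $2$ with algebraic coefficients, then $g(\xi)\notin\mathcal D$.
\item If $\xi$ and $\eta$ lie in different orbits of $\PGL_2(\Q(i))$, then $\xi+\eta$ and $\xi\eta$ are transcendental and do not belong to $\mathcal D$.
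\end{enumerate}
\end{corollary}

\begin{proof}
If $g(\xi)\in\mathcal D$, then $g$ agrees with a M\"obius transformation over $\Q(i)$ at the transcendental point $\xi$, so it has degree $1$. In the second part, $\xi$ and $\eta$ are algebraically independent. The three numbers $\xi,\eta,\xi+\eta$ are then dependent but pairwise independent, so they cannot all lie in $\mathcal D$. The product is treated alike.
\end{proof}

Theorem \ref{ThSeq} imposes no condition on denominators or on Galois conjugates. It therefore applies to partial quotients which are not integers.

\begin{theorem}
Let $(a_j,b_j)$, $1\le j\le m$, be pairs of different positive real algebraic numbers. The numbers $\tau_{a_j,b_j}$ are algebraically independent if and only if no two of their sequences $(T_n)$, given by \eqref{EqTrace}, ultimately agree up to a shift.
\end{theorem}

\begin{proof}
We check that the proof of Proposition \ref{PropCF} applies. The estimate \eqref{EqQuasi} follows from the same identity, since the entries are non-negative and the $z_n$ lie in a compact subset of $(0,\infty)$. In step \textsc{ii}, a common eigenvector of $A_n$ and $A_nS$ would be common to $A_n$ and $B_n$, whose commutator does not have trace $2$. The rest is unchanged, so \eqref{EqCrit} and its converse hold.
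\end{proof}

\section{Final remarks}

Our results cover doubling words, not all automatic words, and they do not bear on whether real algebraic numbers of degree at least three have unbounded partial quotients. The proof of Lemma \ref{LemMahler} uses little about the shape of the recursion. The restriction comes from Section 4, where we need the invariant form \eqref{EqForm} and the line $L$. We have neither when rule (T) is applied with three arbitrary words $X_n$.

A statement for all words of low complexity would also need a further kind of exception. The four numbers $\sum_{n\ge0}\epsilon_n2^{-2^n}$, where $(\epsilon_n)$ repeats a pattern $(1,\pm1,\pm1)$, have folded continued fractions with bounded partial quotients \cite{vdps}. They are pairwise algebraically independent by Mahler's method \cite{nis}, yet they satisfy a linear relation. We do not know whether two non-quadratic automatic continued fractions can be algebraically dependent without being related by a M\"obius transformation.

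\end{document}
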